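\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand\HH{\mathbb{H}}
\newcommand\osc{\operatorname{osc}}

\begin{document}

\title{The Heat Kernel on Cartan--Hadamard Manifolds of Pinched Negative Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Cartan--Hadamard manifolds, heat kernel, resolvent, Martin boundary.}

\begin{abstract}
The comparison theorems of Debiard--Gaveau--Mazet and Cheeger--Yau bound the heat kernel of a pinched Cartan--Hadamard manifold from both sides, but their bounds differ by a factor exponential in time and distance. Matching bounds have required symmetry or further regularity of the geometry. We assume only the curvature bounds, and allow an arbitrary bounded potential. We show that the heat kernel at time $t$ and distance $d$ is given by a saddle point formula in the Green function, with relative error $O(1/d)$, whenever the saddle point stays away from the spectrum. This covers all times from $0$ to a multiple of $d$. At later times the formula is false in general. The proof rests on a zero-free region for the resolvent kernel that is uniform in distance and energy.

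As applications, we obtain uniform asymptotics for the logarithmic gradient of the heat kernel, and identify its space-time Martin limits in this range.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a complete, simply connected Riemannian manifold of dimension $n\ge2$ with sectional curvatures in $[-b^2,-a^2]$, where $0<a\le b$. Let $V$ be a smooth bounded real function and put $H=-\Delta+V$, with $\Delta=\operatorname{div}\nabla$. The heat kernel $p_t(x,y)$ is the kernel of $e^{-tH}$, so that
\[
\partial_tp_t(\cdot,y)=-Hp_t(\cdot,y),\qquad p_t(\cdot,y)\to\delta_y\quad(t\to0).
\]
We write $d=d(x,y)$ for the distance. The Euclidean heat kernel is
\[
E_t(d)=(4\pi t)^{-n/2}e^{-d^2/4t}.
\]
The basic estimates for $p_t$ come from comparison with space forms \cite{DGM,CY}.

\begin{theorem}[Debiard--Gaveau--Mazet, Cheeger--Yau]\label{comp}
Let $V=0$, and let $p^{(\kappa)}_t(d)$ be the heat kernel of the space form of curvature $-\kappa^2$. Then
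\[
p_t^{(b)}(d)\le p_t(x,y)\le p_t^{(a)}(d)\le E_t(d).
\]
\end{theorem}

The size of the comparison kernels was determined in \cite{DM}.

\begin{theorem}[Davies--Mandouvalos]\label{DMthm}
For all $t>0$ and $d\ge0$,
\[
p^{(1)}_t(d)\asymp E_t(d)\,e^{-(n-1)^2t/4-(n-1)d/2}\,(1+d)(1+d+t)^{(n-3)/2}.
\]
\end{theorem}

If $a<b$, the bounds of Theorem~\ref{comp} therefore differ by a factor exponential in $t+d$. Matching bounds are known on symmetric spaces \cite{AJ} and on harmonic $AN$ groups \cite{ADY}. Chen and Hassell \cite{CH} proved them on asymptotically hyperbolic Cartan--Hadamard manifolds without eigenvalues or a threshold resonance. The formula of Elworthy and Truman \cite{ET} gives them for bounded $t$, under a bound on the second derivatives of the volume density. When $M$ covers a closed manifold, Ledrappier \cite{Le} proved a central limit theorem for Brownian motion, and Ledrappier and Lim \cite{LL} found the behaviour of $p_t(x,y)$ as $t\to\infty$ with $x,y$ fixed. We know of no matching bounds under the curvature assumption alone, even at $t=1$.

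The elliptic theory needs no additional structure. Let $\lambda_0$ be the bottom of the spectrum of $H$, and let
\[
G_z(x,y)=\int_0^\infty e^{-zt}p_t(x,y)\,dt,\qquad \operatorname{Re}z>-\lambda_0,
\]
be the resolvent kernel. The following is proved in \cite{An}; see also \cite{AS,KL}.

\begin{theorem}[Ancona]\label{anc}
Let $\mu$ range over a compact subset of $(-\lambda_0,\infty)$. If $q$ lies on the geodesic segment $[x,y]$, at distance at least $1$ from its ends, then
\[
G_\mu(x,y)\asymp G_\mu(x,q)G_\mu(q,y).
\]
Moreover, for each $o\in M$ the quotient $G_\mu(x,y)/G_\mu(o,y)$ has a limit $K_\mu(x,\xi)$ as $y$ tends to a point $\xi$ of the sphere at infinity.
\end{theorem}

This raises the problem of finding sharp heat kernel estimates in the same generality. Distance alone cannot express them, and we shall express them through the Green function. For $x\ne y$ and real $\mu>-\lambda_0$ put
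\[
\tau_\mu(x,y)=-\partial_\mu\log G_\mu(x,y),\qquad
\sigma_\mu(x,y)^2=\partial_\mu^2\log G_\mu(x,y).
\]
As in Ancona's theorem, we keep a fixed distance from the spectrum. Fix $\delta>0$, call $\mu$ \emph{admissible} if $\mu\ge-\lambda_0+\delta$, and set
\[
k=\max(1,\mu)^{1/2},\qquad t_*(x,y)=\tau_{-\lambda_0+\delta}(x,y).
\]
Positive constants $c,C,d_0,\epsilon$, and those implied by $O$ and $\asymp$, depend only on $M$, $\sup|V|$ and $\delta$.

\begin{theorem}[Heat kernel on pinched Cartan--Hadamard manifolds]\label{main}
Let $d\ge d_0$. Then $t_*(x,y)\asymp d$, and every $t\in(0,t_*(x,y)]$ equals $\tau_\mu(x,y)$ for exactly one admissible $\mu$. For this $\mu$,
\begin{equation}\label{saddle}
p_t(x,y)=\frac{e^{\mu t}\,G_\mu(x,y)}{\sqrt{2\pi}\,\sigma_\mu(x,y)}\Big(1+O(d^{-1})\Big),
\end{equation}
and $\partial_t^2\log p_t(x,y)=-\sigma_\mu(x,y)^{-2}(1+O(d^{-1}))$. In particular, throughout $0<t\le t_*(x,y)$,
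\begin{equation}\label{twosided}
p_t(x,y)\asymp \frac{d}{t^{3/2}}\ \inf_{\nu>-\lambda_0}e^{\nu t}G_\nu(x,y).
\end{equation}
\end{theorem}

\begin{remark}
No derivative of the curvature or of $V$ is assumed bounded, and neither is assumed periodic or convergent at infinity. The estimates are uniform as $t/d\to0$. For $d\le d_0$ and bounded $t$, Theorem~\ref{comp} already gives $p_t\asymp E_t(d)$.
\end{remark}

\begin{remark}
We do not obtain matching bounds for $t>t_*$. Some restriction of this kind is necessary: Section~\ref{models} gives examples with $V=0$ in which both \eqref{saddle} and \eqref{twosided} fail at large times. On the other hand, for $V=0$ and $\delta=\lambda_0/2$, the points $y$ not covered by the theorem carry only $O(e^{-ct})$ of the heat (Proposition~\ref{mass}).
\end{remark}

The main step in the proof is a statement about complex spectral parameters.

\begin{theorem}[Zero-free region for the resolvent]\label{zerofree}
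If $\mu$ is admissible, $d>2$ and $|\zeta|\le\epsilon k^{3/2}$, then
\[
G_{\mu+\zeta}(x,y)=G_\mu(x,y)\exp\Big(-\frac{\zeta d}{2k}+v(\zeta,x,y)\Big),
\]
where $v$ is holomorphic in $\zeta$, vanishes at $\zeta=0$, and satisfies $|v|\le Cd$ and $|\nabla_xv|\le C\sqrt k$.
\end{theorem}

Our first application concerns the logarithmic gradient. For $V=0$, Arnaudon and Simon \cite[Theorem 4.1]{ArS} showed that the left side of \eqref{gradeq} below is $o(d)$ as $y\to\infty$, with $x$ fixed and $t$ in a compact subset of $(0,1]$. We obtain a rate, uniformly in all three variables.

\begin{theorem}\label{grad}
If $d\ge d_0$ and $0<t\le t_*(x,y)$, then
\begin{equation}\label{gradeq}
\Big|\nabla_x\log p_t(x,y)+\frac d{2t}\nabla_xd\Big|\le C\Big(\sqrt{\frac dt}+\frac dt\,e^{-cd}\Big).
\end{equation}
\end{theorem}

The second extends Ancona's identification of Martin limits to space-time.

\begin{theorem}\label{ratio}
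Let $y_j\to\xi$, let $\mu_j\to\mu\in(-\lambda_0,\infty)$, and put $t_j=\tau_{\mu_j}(o,y_j)$. Then, for all $x\in M$ and $s\in\mathbb R$,
\[
\frac{p_{t_j+s}(x,y_j)}{p_{t_j}(o,y_j)}\longrightarrow e^{\mu s}K_\mu(x,\xi).
\]
\end{theorem}

Formula \eqref{saddle} has the shape of Daniels' approximation \cite{Da}. Lalley \cite{La} proved such approximations for random walks on homogeneous trees and used them to study the space-time Martin boundary. The closest earlier work on manifolds is \cite{CH}. There the phase is factored out of the resolvent, and the inversion contour is taken through a saddle point at which the resolvent is positive. We use the same device. However, the information on the resolvent in \cite{CH} comes from a parametrix at infinity, which a general $M$ does not have.

We obtain it instead from a Riccati equation for $\log G_{\mu+\zeta}$, solved as a power series in $\zeta$. Convergence of the series reduces to one linear Lipschitz estimate. For bounded $\mu$ this estimate follows from Theorem~\ref{anc} by an oscillation argument like those of \cite{AS,An}. For large $\mu$ we use the two-point maximum principle of Ishii and Lions \cite{IL}, in the Riemannian form found in \cite{AC}, together with the strict convexity of spheres.

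Section~\ref{prelim} collects preliminary bounds and Section~\ref{models} treats two models. Section~\ref{vertical} bounds the resolvent on vertical lines. The Lipschitz estimate is proved in Section~\ref{lipschitz}, Theorem~\ref{zerofree} in Section~\ref{nonvanishing}, and Theorem~\ref{main} in Section~\ref{asymptotics}. Sections~\ref{gradient} and \ref{martin} contain the applications, and Section~\ref{open} two questions.

\section{Analysis on pinched Cartan--Hadamard manifolds}\label{prelim}

From now on $y$ is fixed, $r=d(\cdot,y)$ and $\partial_r=\nabla r$. For admissible $\mu$ we write $h=G_\mu(\cdot,y)$. Hessian comparison gives
\begin{equation}\label{hess}
\nabla^2r(X,X)\ge a\big(|X|^2-\langle X,\partial_r\rangle^2\big),\qquad
0\le\Delta r\le(n-1)b\coth(br).
\end{equation}

Balls of radius $\varrho\le1$ have uniformly controlled geometry, and small balls carry uniformly $C^1$ harmonic coordinates \cite{JK}. So the usual interior estimates hold with uniform constants; for the parabolic ones see \cite{SC}. With $B=B(x,\varrho)$, we use the following.
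\begin{itemize}
\item[(a)] $|\nabla u(x)|\le C(\varrho^{-1}\sup_B|u|+\varrho\sup_B|\Delta u|)$.
\item[(b)] Positive solutions of $(H+\mu)u=0$ satisfy Harnack's inequality at scale $1/k$. With (a), this gives $|\nabla\log h|\le Ck$ on $\{r\ge1/4\}$.
\item[(c)] The Dirichlet heat kernel of $H$ in $B$ satisfies $p_s^B(x,w)\ge c\varrho^{-n}$ for $w\in B(x,\varrho/2)$ and $\varrho^2\le s\le2\varrho^2$.
\item[(d)] If $\partial_su+Hu=0$ on $(-\varrho^2,0]\times B$, then $|\partial_su(0,x)|\le C\varrho^{-2}\sup|u|$.
\end{itemize}

Theorems~\ref{comp} and \ref{DMthm} and the Feynman--Kac formula give
\begin{equation}\label{crude}
c\,e^{-C(t+d)}E_t(d)\le p_t(x,y)\le e^{Ct}E_t(d).
\end{equation}
By the spectral theorem we also have $p_t(x,y)\le Ce^{-\lambda_0t}$ for $t\ge1$.

Let $T$ be a random variable with density
\[
f(t)=e^{-\mu t}p_t(x,y)/G_\mu(x,y),\qquad t>0.
\]
Then $\mathbb Ee^{-\zeta T}=G_{\mu+\zeta}/G_\mu$, and $T$ has mean $\tau_\mu$ and variance $\sigma_\mu^2$.

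\begin{lemma}\label{real}
There are $k_0\ge1$ and $\epsilon_0\in(0,1/2)$ with the following properties.
\begin{itemize}
\item[(i)] If $\mu=k^2\ge k_0^2$ and $d\ge1/4$, then $|\log(k^{(3-n)/2}e^{kd}G_\mu)|\le Cd$.
\item[(ii)] For $\mu$ in a bounded subset of $[-\lambda_0+\delta/2,\infty)$, we have $G_\mu\ge ce^{-Cd}$ for all $d$, $G_\mu\le Ce^{-cd}$ for $d\ge1/4$, and $\int_{B(x,1)}G_\mu(x,w)\,dw\le C$. Here the constants also depend on the subset.
\item[(iii)] If $\mu$ is admissible, $d\ge1/4$ and $|\zeta|\le\epsilon_0k^{3/2}$, then
\begin{equation}\label{mean}
|e^{\zeta d/2k}G_{\mu+\zeta}|\le e^{Cd}G_\mu,\qquad |\tau_\mu-d/2k|\le Cdk^{-3/2}.
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
For $\kappa d\ge1/4$, the Euclidean resolvent satisfies
\[
\int_0^\infty e^{-\kappa^2t}E_t(d)\,dt\asymp\kappa^{(n-3)/2}d^{-(n-1)/2}e^{-\kappa d}.
\]
Taking $\kappa=\sqrt{k^2\pm C}$ and using \eqref{crude} gives (i).

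For the lower bound in (ii), integrate \eqref{crude} over $1+d\le t\le2+d$. For the upper bounds, use \eqref{crude} up to time $\max(1,c'd)$, with $c'$ small, and $e^{-\mu t}p_t\le Ce^{-\delta t/2}$ afterwards.

In (iii) we may take $\zeta$ real, since $|G_z|\le G_{\operatorname{Re}z}$. If $k\ge2k_0$, use (i) and $\sqrt{k^2+\zeta}=k+\zeta/2k+O(1)$. If $k\le2k_0$, use (ii), with $\epsilon_0(2k_0)^{3/2}\le\delta/2$. The bound on $\tau_\mu$ follows by Jensen's inequality with $\zeta=\pm\epsilon_0k^{3/2}$.
\end{proof}

\section{The heat kernel in two model cases}\label{models}

\subsection*{The heat kernel on $\HH^3$}
Here $G_z=e^{-d\sqrt{z+1}}/(4\pi\sinh d)$. With $\kappa=\sqrt{\mu+1}$ we find $\tau_\mu=d/2\kappa$ and $\sigma_\mu^2=d/4\kappa^3$. At $t=\tau_\mu$,
\[
\frac{e^{\mu t}G_\mu}{\sqrt{2\pi}\,\sigma_\mu}=(4\pi t)^{-3/2}\frac d{\sinh d}\,e^{-t-d^2/4t},
\]
which is exactly the heat kernel.

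\subsection*{A manifold with a ground state}
Let $a<b$. Take a rotationally symmetric metric whose radial curvature is $-a^2$ on a large ball, $-b^2$ outside a larger ball, and monotone in between. The tangential curvature is an average of the radial curvature, so the metric is pinched. The essential spectrum of $-\Delta$ starts at $(n-1)^2b^2/4$, while $\lambda_0$ is close to $(n-1)^2a^2/4$. Thus $\lambda_0$ is an isolated eigenvalue, with a normalized eigenfunction $\varphi>0$.

Fix $x\neq y$ and let $\eta=\mu+\lambda_0\to0$. Then $G_\mu-\varphi(x)\varphi(y)/\eta$ is holomorphic at $\eta=0$, so $\tau_\mu\sim\sigma_\mu\sim1/\eta$. Also $p_t\sim e^{-\lambda_0t}\varphi(x)\varphi(y)$ as $t\to\infty$. Hence the ratio of $p_t$ to the main term of \eqref{saddle} tends to $\sqrt{2\pi}/e\ne1$, however large $d$ is. The ratio of the two sides of \eqref{twosided} is of order $\sqrt t/d$, and is unbounded.

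\subsection*{Conclusion}
The first model suggests that $T$ has mean of order $d/k$ and variance of order $d/k^3$. The second shows that it need not be close to Gaussian when $\mu$ approaches $-\lambda_0$. For admissible $\mu$ we shall control $G_{\mu+i\theta}/G_\mu$ in two ways: by an upper bound for all $\theta$, and by an expansion of its logarithm for $|\theta|\le\epsilon k^{3/2}$.

\section{Resolvent upper bounds on vertical lines}\label{vertical}

\begin{proposition}\label{decay}
If $\mu$ is admissible, $\theta\in\mathbb R$ and $d\ge3$, then
\[
|G_{\mu+i\theta}(x,y)|\le G_\mu(x,y)\,(1+\theta^2/k^4)^{-ckd}.
\]
\end{proposition}

\begin{proof}
Put $z=\mu+i\theta$, $u=G_z(\cdot,y)$ and $\phi=u/h$, so that $|\phi|\le1$. Let $r(x)\ge2$, $\varrho=1/k$, $B=B(x,\varrho)$ and $S=\sup_B|\phi|$.

The function $e^{zs}u$ solves the heat equation in $B$. If $P^B\ge0$ is the lateral Poisson kernel, then
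\[
u(x)=e^{-zs}\int_Bp_s^B(x,w)u(w)\,dw+\int_0^s\!\!\int_{\partial B}e^{-zs'}P^B_{s'}(x,w)u(w)\,dw\,ds'.
\]
Average over $s\in[\varrho^2,2\varrho^2]$ and divide by $h(x)$. This gives
\[
\phi(x)=\int e^{-i\theta s}\phi(w)\,\Pi(ds,dw),
\]
where $\Pi$ is a positive measure on $[0,2\varrho^2]\times\overline B$ that does not depend on $\theta$. Setting $\theta=0$ shows that its mass is $1$. By (b) and (c), $\Pi$ dominates $c_1$ times the uniform probability measure on $[\varrho^2,2\varrho^2]\times B(x,\varrho/2)$. That measure is a product, so
\[
|\phi(x)|\le S\Big(1-c_1+c_1\Big|\frac{\sin(\theta\varrho^2/2)}{\theta\varrho^2/2}\Big|\Big)
\le S\big(1-c\min(1,\theta^2/k^4)\big).
\]
Applying (d) to $e^{zs}u$ and using (b) also gives $|\theta|\,|\phi(x)|\le Ck^2S$. Together these imply
\[
|\phi(x)|\le(1+\theta^2/k^4)^{-c}\sup_{r\ge r(x)-1/k}|\phi|.
\]
Starting at distance $d$, this inequality can be iterated at least $k(d-2)\ge kd/3$ times.
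\end{proof}

Comparing second derivatives at $\theta=0$ gives $\sigma_\mu^2\ge cd/k^3$. Hence $\tau_\mu\ge\int_\mu^{\mu+k^2}\sigma_\nu^2\,d\nu\ge cd/k$. With \eqref{mean}, we have shown that
\begin{equation}\label{moments}
\tau_\mu\asymp d/k,\qquad\sigma_\mu^2\ge cd/k^3\qquad(d\ge3).
\end{equation}

\section{Lipschitz bounds for the conditioned operator}\label{lipschitz}

Fix an admissible $\mu$. On $M\setminus\{y\}$ define
\[
LF=-h^{-1}(H+\mu)(hF)=\Delta F+2\langle\nabla\log h,\nabla F\rangle .
\]
This operator generates the diffusion conditioned to end at $y$. This section proves the following two statements.

\begin{proposition}\label{drift}
On $\{r\ge1\}$ we have $|\nabla\log h+k\partial_r|\le C\sqrt k$.
\end{proposition}

\begin{proposition}\label{lip}
Let $F\in C^\infty(M)$ be real, vanish on $B(y,1)$, and grow at most polynomially in $r$. If $|LF|\le1$, then
\[
|F|\le Cr/k,\qquad|\nabla F|\le Ck^{-1/2}.
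\]
\end{proposition}

We begin with the bound on $|F|$. The function $\Psi=G_{\mu-\delta/2}(\cdot,y)/h$ satisfies $L\Psi<0$. By Jensen's inequality and \eqref{moments}, it grows exponentially in $r$. Subtracting small multiples of $\Psi$, we see that the maximum principle for $L$ holds on unbounded open subsets of $M\setminus\{y\}$, for functions of polynomial growth.

For bounded $\rho$ vanishing on $B(y,1)$, put
\[
U\rho(u)=\frac1{h(u)}\int_MG_\mu(u,w)\rho(w)h(w)\,dw.
\]
Then $LU\rho=-\rho$. The resolvent identity $\int G_\mu(u,w)h(w)\,dw=-\partial_\mu G_\mu(u,y)$ gives $|U\rho|\le\tau_\mu(\cdot,y)\sup|\rho|$. Moreover $U\rho\to0$ at $y$, since $hU\rho$ is smooth there and $h\to\infty$. The maximum principle now yields
\begin{equation}\label{rep}
F=U\rho,\qquad\rho=-LF,
\end{equation}
and $|F|\le Cr/k$ follows from \eqref{mean}.

For the gradient bounds we distinguish two regions, with $k_1$ a sufficiently large constant:
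\begin{itemize}
\item[(i)] $k\ge k_1$;
\item[(ii)] $k\le k_1$.
\end{itemize}
Throughout, $\chi$ is a smooth function with values in $[0,1]$, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$.

\subsection*{Region (i)}
Here $\mu=k^2$. Both propositions follow from one lemma.

\begin{lemma}\label{twopoint}
For every $A\ge1$ there are $k_A$ and $C_A$ with the following property. Let $k\ge k_A$ and $\kappa\in\{0,1\}$. Suppose that $F\in C^2(M)$ is real, vanishes on $B(y,1/2)$, and satisfies $|F|\le A(1+r)$ and
\begin{equation}\label{ineq}
\big|\Delta F-2k\partial_rF+\kappa|\nabla F|^2\big|\le A\big(k+\sqrt k\,|\nabla F|\big)
\end{equation}
away from $y$. Then $|\nabla F|\le C_A\sqrt k$.
\end{lemma}

\begin{proof}
We shall choose $R,N\ge1$ depending on $A$. Take a smooth concave function $\omega$ on $[0,\infty)$ with
\[
\omega(0)=0,\qquad\omega'\ge1,\qquad4\omega''\le-N\omega'\ \text{ on }[0,R].
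\]
It suffices to show, for each $\eta\in(0,1)$, that
\[
Z(w,w')=F(w')-F(w)-\omega\big(\sqrt k\,d(w,w')\big)-\eta r(w)^2-\eta r(w')^2\le0 .
\]
Indeed, letting $\eta\to0$ then gives the lemma with $C_A=\omega'(0)$. In this proof, implied constants and the constants $A_1,A_2$ depend on $A$, but not on $R$ or $N$.

Suppose that $Z$ is positive somewhere. It then has a positive maximum at a pair $w\ne w'$. Positivity and $|F|\le A(1+r)$ give $\eta r\le4A$ at both points. So the gradient and Laplacian of $\eta r^2$ are $O(1)$ there.

Let $\gamma:[0,l]\to M$ be the unit speed geodesic from $w$ to $w'$, and put
\[
P=\sqrt k\,\omega'(\sqrt k\,l)\in\big[\sqrt k,\ \omega'(0)\sqrt k\big].
\]
The first order conditions are
\[
\nabla F(w)=P\dot\gamma(0)+O(1),\qquad\nabla F(w')=P\dot\gamma(l)+O(1).
\]
For large $k$ these vectors are nonzero, so neither point lies in $B(y,1/2)$. Let $\alpha,\alpha'$ be the derivatives of $r\circ\gamma$ at $0$ and $l$. Since $r$ is convex, $\alpha\le\alpha'$. From \eqref{ineq},
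\begin{equation}\label{atpoints}
\begin{aligned}
|\Delta F(w)-2kP\alpha+\kappa P^2|&\le A_1\sqrt k\,P,\\
|\Delta F(w')-2kP\alpha'+\kappa P^2|&\le A_1\sqrt k\,P.
\end{aligned}
\end{equation}

First suppose that $\sqrt k\,l>R$. Vary one point at a time, and use $\omega''\le0$ and the Laplacian bound in \eqref{hess}. Both $\Delta F(w')$ and $-\Delta F(w)$ are at most
\[
(n-1)b\coth(bl)\,P+O(1)=O(\sqrt k\,P).
\]
So \eqref{atpoints} gives
\[
\frac{\kappa P}{2k}-\frac{A_2}{\sqrt k}\le\alpha\le\alpha'\le\frac{\kappa P}{2k}+\frac{A_2}{\sqrt k}.
\]
Thus $\alpha'-\alpha\le2A_2/\sqrt k$, and $|\alpha|,|\alpha'|\le1/2$ for large $k$. By convexity $|(r\circ\gamma)'|\le1/2$ along all of $\gamma$, which in particular avoids $y$. Now \eqref{hess} gives $(r\circ\gamma)''\ge3a/4$, so $\alpha'-\alpha>3aR/(4\sqrt k)$. This is a contradiction if $R=\max(1,3A_2/a)$.

Next suppose that $\sqrt k\,l\le R$. Move both points along geodesics, in the directions of a parallel unit normal field along $\gamma$. The first variation of their distance vanishes, and the second is at most $b^2l$. Do this for $n-1$ orthonormal fields. Then move the two points apart along $\gamma$, each at unit speed. Adding the $n$ second order conditions gives
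\begin{align*}
\Delta F(w')-\Delta F(w)&\le4k\,\omega''(\sqrt k\,l)+(n-1)b^2lP+O(1)\\
&\le-N\sqrt k\,P+(n-1)b^2RP/\sqrt k+O(1).
\end{align*}
By \eqref{atpoints} and $\alpha\le\alpha'$, the left side is at least $-2A_1\sqrt k\,P$. With $N=2A_1+1$, this is a contradiction for large $k$.
\end{proof}

To prove Proposition~\ref{drift}, put $Q=k^{(3-n)/2}e^{kr}h$. Then
\[
\Delta Q-2k\partial_rQ=(k\Delta r+V)Q.
\]
On $\{r\ge1/2\}$ we have $|\log Q|\le Cr$ by Lemma~\ref{real}(i), and $|\nabla Q|\le CkQ$ by (b). Hence $\widetilde Q=1+\chi(2r)(Q-1)$ is positive and satisfies
\[
|\log\widetilde Q|\le Cr,\qquad|\Delta\widetilde Q-2k\partial_r\widetilde Q|\le Ck\widetilde Q.
\]
Lemma~\ref{twopoint} with $\kappa=1$ applies to $\log\widetilde Q$. Its conclusion on $\{r\ge1\}$ is Proposition~\ref{drift}.

Now let $F$ be as in Proposition~\ref{lip}. We know that $|kF|\le Cr$. By Proposition~\ref{drift},
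\[
|\Delta(kF)-2k\partial_r(kF)|\le k+C\sqrt k\,|\nabla(kF)|.
\]
Lemma~\ref{twopoint} with $\kappa=0$ gives $|\nabla F|\le Ck^{-1/2}$. These two applications of the lemma fix $k_1$.

\subsection*{Region (ii)}
Here Proposition~\ref{drift} is contained in (b), and it remains to prove $|\nabla F(w)|\le C$. It suffices to show that
\begin{equation}\label{osc}
\osc_{B(w,1/2)}F\le C,
\end{equation}
for we can then apply (a) to $h(F-F(w))/h(w)$ when $r(w)\ge1$. If $r(w)\le10$, then \eqref{osc} follows from $|F|\le Cr$. So assume $r(w)>10$.

Write $G=G_\mu$ and $g=\min(G,1)$. By Lemma~\ref{real}(ii), $g\asymp G$ at distances at least $1/4$. By that lemma and (b), $g$ changes by a bounded factor when one argument moves a bounded distance. Also
\begin{equation}\label{L2}
\int_Mg(q,v)^2\,dv\le C\qquad(q\in M).
\end{equation}
Indeed, for $d(q,v)\ge2$ we have $g(q,v)\le C(H+\mu)^{-1}1_{B(q,1)}(v)$, and $(H+\mu)^{-1}$ has norm at most $1/\delta$ on $L^2$.

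Let $\gamma$ be the complete unit speed geodesic with $\gamma(0)=w$ and $\gamma(r(w))=y$. Let $\gamma(\ell(u))$ be the orthogonal projection of $u$ on $\gamma$. The function $\ell$ is $1$-Lipschitz. Put $D_s=\{\ell\le s\}$. We claim that
\begin{equation}\label{gate}
g(u,v)\asymp g(u,\gamma(s))\,g(\gamma(s),v)\quad\text{if }\ell(u)\le s\le\ell(v),\ \ \ell(v)-\ell(u)\ge1.
\end{equation}
Let $u_0,v_0$ be the projections of $u,v$. The triangle $uu_0v_0$ has a right angle at $u_0$, and $d(u_0,v_0)\ge1$. By comparison, its angle at $v_0$ is at most $\pi/2-c$. So the angle at $v_0$ between $u$ and $v$ is at least $c$. Applying comparison to these two hinges gives
\[
d(u,v)\ge d(u,u_0)+d(u_0,v_0)+d(v_0,v)-C.
\]
Thus $\gamma(s)$ is within bounded distance of $[u,v]$, and \eqref{gate} follows from Theorem~\ref{anc}.

\begin{lemma}\label{contract}
There are $N\ge5$ and $\vartheta<1$ such that, if $s+N\le r(w)-2$ and $W$ is a bounded solution of $LW=0$ on $D_{s+N}$, then
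\[
\osc_{D_s}W\le\vartheta\,\osc_{D_{s+N}}W.
\]
\end{lemma}

\begin{proof}
Put $q=\gamma(s+2)$, $q'=\gamma(s+N)$ and
\[
Y(u)=G(u,q)\,h(q)/h(u).
\]
Then $LY=0$ on $D_{s+N}\setminus B(q,1)$. It is bounded there, by \eqref{gate} at $q'$. With constants independent of $N$, we have $Y\le C_0$ on $\partial B(q,1)$, and $Y\ge c_0$ on $D_s$ by \eqref{gate}.

If $\ell(u)=s+N$, apply \eqref{gate} at $q'$ to each of the three factors of $Y(u)$. This gives $Y(u)\le Cg(q,q')^2\le Ce^{-cN}$. Fix $N$ so that this is at most $c_0/2$.

Suppose that $W\ge0$. By Harnack's inequality, $W\ge c_1W(q)$ on $\partial B(q,1)$. The maximum principle on $D_{s+N}\setminus B(q,1)$ gives
\[
W\ge c_1W(q)\,(Y-c_0/2)/C_0.
\]
Hence $W\ge c_2W(q)$ on $D_s$. For general $W$, apply this to $W-\inf W$ and to $\sup W-W$. The lemma follows with $\vartheta=1-c_2$.
\end{proof}

Let $J=\lfloor r(w)\rfloor-2$, and split $M$ into the sets
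\[
S_3=\{\ell<4\},\qquad S_j=\{j\le\ell<j+1\}\ \ (4\le j<J),\qquad S_J=\{\ell\ge J\}.
\]
By \eqref{rep}, $F=\sum_jF_j$ with $F_j=U(\rho1_{S_j})$. Put $q_j=\gamma(j)$. For $v\in S_j\setminus B(y,1)$,
\begin{equation}\label{slab}
h(v)\le Cg(v,q_j)\,g(q_j,y).
\end{equation}
For $j<J$ this is \eqref{gate} at $\gamma(j+1)$. For $j=J$ it holds because $d(q_J,y)\le3$.

If $j\ge4$, $u\in D_{j-1}$ and $v\in S_j\setminus B(y,1)$, then \eqref{gate} and \eqref{slab} give
\[
G(u,v)h(v)/h(u)\le Cg(q_j,v)^2 .
\]
So $|F_j|\le C$ on $D_{j-1}$, by \eqref{L2}. On this set $LF_j=0$. Iterating Lemma~\ref{contract} gives $\osc_{D_1}F_j\le C\vartheta^{j/N}$.

Finally, for $u\in B(w,1/2)$, \eqref{slab}, \eqref{L2} and Lemma~\ref{real}(ii) give
\[
|F_3(u)|\le C\int G(u,v)g(u,v)\,dv\le C.
\]
Since $B(w,1/2)\subset D_1$, summing over $j$ proves \eqref{osc}. This completes the proof of Propositions~\ref{drift} and \ref{lip}. \qed

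\section{Nonvanishing of the resolvent near the real axis}\label{nonvanishing}

\begin{proof}[Proof of Theorem~\ref{zerofree}]
For complex $|\eta|\le\epsilon_0$, put
\[
\zeta=k^{3/2}\eta,\qquad\beta=\frac\zeta{2k}=\frac{\sqrt k\,\eta}2,\qquad
\psi_\eta=e^{\beta r}\,\frac{G_{\mu+\zeta}(\cdot,y)}h .
\]
Since $L(G_{\mu+\zeta}/h)=\zeta\,G_{\mu+\zeta}/h$, we have
\begin{equation}\label{psieq}
(L-2\beta\partial_r)\psi_\eta=\big(\beta(2k+Lr)-\beta^2\big)\psi_\eta.
\end{equation}
By Proposition~\ref{drift}, $|2k+Lr|\le C\sqrt k$ on $\{r\ge1\}$. So the coefficient on the right of \eqref{psieq} is $O(k)$ there.

We first cut off the pole. By \eqref{mean}, $|\psi_\eta|\le C$ on $\{1/2\le r\le3\}$. Apply (a) to $G_{\mu+\zeta}$ with $\varrho=1/2k$, and use (b). This gives $|\nabla\psi_\eta|\le Ck$ on $\{1\le r\le2\}$. Since $\psi_0=1$, Schwarz's lemma gives $|\psi_\eta-1|\le1/2$ on this annulus for $|\eta|\le\epsilon_1$, where $\epsilon_1>0$ is a constant. Therefore $\widetilde\psi_\eta=1+\chi(r)(\psi_\eta-1)$ satisfies
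\[
(L-2\beta\partial_r)\widetilde\psi_\eta=W_\eta\widetilde\psi_\eta,\qquad|W_\eta|\le Ck,
\]
on $M\setminus\{y\}$, with $W_\eta$ holomorphic in $|\eta|\le\epsilon_1$ and $W_0=0$. By Cauchy's estimates, its Taylor coefficients obey $|W^{(j)}|\le Ck\epsilon_1^{-j}$.

Near any given point and for small $\eta$, we may expand
\[
\log\widetilde\psi_\eta=\sum_{j\ge1}v_j\eta^j .
\]
This defines smooth real functions $v_j$ on $M$ that vanish on $B(y,1)$.

Each $v_j$ has polynomial growth. Indeed, for $r\ge2$ we have $\psi_\eta=\mathbb Ee^{-\eta X}$, with $X=k^{3/2}(T-r/2k)$. By \eqref{mean} and Jensen's inequality, $\mathbb Ee^{\epsilon_0|X|/r}\le C$. So the moments of $X$, and hence its cumulants, grow polynomially in $r$.

The equation for $\log\widetilde\psi_\eta$ is a Riccati equation. Its coefficient of $\eta^j$ reads, with $v_0=0$,
\[
Lv_j=W^{(j)}+\sqrt k\,\partial_rv_{j-1}-\sum_{i=1}^{j-1}\langle\nabla v_i,\nabla v_{j-i}\rangle .
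\]
Let $m_0=0$ and $m_j=k^{-1}\sup|Lv_j|$. Whenever $m_j$ is finite, Proposition~\ref{lip} gives
\begin{equation}\label{vj}
|v_j|\le Cm_jr,\qquad|\nabla v_j|\le Cm_j\sqrt k .
\end{equation}
By induction every $m_j$ is finite, and
\[
m_j\le C\Big(\epsilon_1^{-j}+m_{j-1}+\sum_{i=1}^{j-1}m_im_{j-i}\Big).
\]
Thus $m_j$ is at most the $j$th Taylor coefficient of the solution $\Gamma(\eta)$ of
\[
\Gamma=C\Big(\frac\eta{\epsilon_1-\eta}+\eta\Gamma+\Gamma^2\Big),\qquad\Gamma(0)=0 .
\]
This solution is holomorphic near $0$, by the implicit function theorem. So $m_j\le C_1^j$, with $C_1$ independent of $k$ and $y$.

By \eqref{vj}, the series $v=\sum v_j\eta^j$ converges for $|\eta|\le\epsilon=\min(\epsilon_1,1/2C_1)$, and satisfies $|v|\le Cr$ and $|\nabla v|\le C\sqrt k$. Analytic continuation gives $e^v=\widetilde\psi_\eta$ on this disc. Since $\widetilde\psi_\eta=\psi_\eta$ for $r\ge2$, the theorem follows.
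\end{proof}

\section{Heat kernel asymptotics}\label{asymptotics}

Let $\mu$ be admissible, and write $\tau=\tau_\mu(x,y)$ and $\sigma=\sigma_\mu(x,y)$. Theorem~\ref{zerofree} and Cauchy's estimates give $\sigma^2=\partial_\zeta^2v|_{\zeta=0}\le Cd/k^3$. Together with \eqref{moments},
\begin{equation}\label{sizes}
\tau\asymp d/k,\qquad\sigma^2\asymp d/k^3\qquad(d\ge3).
\end{equation}
Recall that $f(t)=e^{-\mu t}p_t(x,y)/G_\mu(x,y)$, and extend $f$ by zero to $t\le0$.

\begin{proposition}\label{llt}
For $d\ge d_0$, uniformly in $u\in\mathbb R$,
\begin{equation}\label{local}
\sigma f(\tau+\sigma u)=(2\pi)^{-1/2}e^{-u^2/2}+O(d^{-1/2}).
\end{equation}
Moreover,
\begin{gather*}
\sigma f(\tau)=(2\pi)^{-1/2}+O(d^{-1}),\qquad\sigma^2f'(\tau)=O(d^{-1/2}),\\
\sigma^3f''(\tau)=-(2\pi)^{-1/2}+O(d^{-1}).
\end{gather*}
\end{proposition}

\begin{proof}
Put
\[
\Phi(s)=e^{is\tau/\sigma}\,G_{\mu+is/\sigma}(x,y)/G_\mu(x,y).
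\]
By Proposition~\ref{decay}, \eqref{sizes} and Bernoulli's inequality,
\begin{equation}\label{tail}
|\Phi(s)|\le\Big(1+\frac{cs^2}{kd}\Big)^{-ckd}\le\Big(1+\frac{cs^2}d\Big)^{-cd}.
\end{equation}
So, for $d_0$ large and $m=0,1,2$, Fourier inversion gives
\begin{equation}\label{inv}
\sigma^{m+1}f^{(m)}(\tau+\sigma u)=\frac1{2\pi}\int_{\mathbb R}(is)^me^{isu}\Phi(s)\,ds .
\end{equation}

We have $\sigma k^{3/2}\asymp\sqrt d$. Hence, for a small constant $\epsilon_2$ and $|s|\le\epsilon_2\sqrt d$, Theorem~\ref{zerofree} and Cauchy's estimates give
\[
\log\Phi(s)=-s^2/2+i\kappa_3s^3+O(s^4/d),\qquad\kappa_3=O(d^{-1/2}).
\]
Decreasing $\epsilon_2$ if necessary, the last two terms have sum at most $s^2/4$ in modulus. In this range, therefore,
\[
\Phi(s)=e^{-s^2/2}(1+i\kappa_3s^3)+O\big(d^{-1}(s^4+s^6)e^{-s^2/4}\big).
\]
By \eqref{tail}, the range $|s|\ge\epsilon_2\sqrt d$ contributes $O(e^{-cd})$ to \eqref{inv}.

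All the assertions follow by evaluating the Gaussian integrals. When $u=0$, the term in $\kappa_3$ integrates to zero for $m=0,2$, and the leading term integrates to zero for $m=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The function $\mu\mapsto\tau_\mu$ is continuous and strictly decreasing, and tends to $0$ at infinity by \eqref{sizes}. It therefore maps the admissible $\mu$ bijectively onto $(0,t_*]$. Also $t_*\asymp d$, again by \eqref{sizes}.

The value of $f(\tau)$ in Proposition~\ref{llt} is \eqref{saddle}. The formula for $\partial_t^2\log p_t=f''/f-(f'/f)^2$ follows from the same proposition.

At $t=\tau_\mu$, the convex function $\nu\mapsto\nu t+\log G_\nu$ is minimized at $\nu=\mu$. By \eqref{sizes}, $\sigma^{-1}\asymp d\,t^{-3/2}$. This proves \eqref{twosided}.
\end{proof}

\section{Gradient estimates}\label{gradient}

\begin{proof}[Proof of Theorem~\ref{grad}]
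Choose $\mu$ with $t=\tau_\mu(x,y)$, and hold $t$ and $\mu$ fixed while differentiating in $x$. With $\phi_\theta=G_{\mu+i\theta}/G_\mu$,
\[
\nabla_xf(t)=\frac1{2\pi}\int_{\mathbb R}e^{i\theta t}\,\nabla_x\phi_\theta\,d\theta .
\]
For $|\theta|\le\epsilon k^{3/2}$, Theorem~\ref{zerofree} gives $|\nabla\phi_\theta|\le C\sqrt k\,|\phi_\theta|$. By \eqref{tail}, this range contributes $O(\sqrt k/\sigma)$.

For the other $\theta$, (a) and (b) give
\[
|\nabla\phi_\theta(x)|\le C(k+|\theta|/k)\sup_{B(x,1/k)}|\phi_\theta| .
\]
Put $s=\sigma\theta$. Then $|s|\ge c\sqrt d$ and $k+|\theta|/k\le Ck(1+|s|)$. By Proposition~\ref{decay}, the supremum obeys the bound in \eqref{tail}, with smaller constants. So this range contributes $O(ke^{-cd}/\sigma)$.

Since $f(t)\asymp1/\sigma$, we obtain
\[
|\nabla\log p_t-\nabla\log G_\mu|\le C(\sqrt k+ke^{-cd}).
\]
By \eqref{mean} and \eqref{sizes}, $k\asymp d/t$ and $|k-d/2t|\le C\sqrt k$. Proposition~\ref{drift} now gives \eqref{gradeq}.
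\end{proof}

\section{Martin limits and the distribution of heat}\label{martin}

\begin{proof}[Proof of Theorem~\ref{ratio}]
Choose $\delta$ so that a compact neighbourhood $I$ of $\mu$ is admissible. By the gradient bound in Theorem~\ref{zerofree} and Cauchy's estimates, the functions $\tau_\nu(\cdot,y_j)$ and $\sigma_\nu(\cdot,y_j)^2$ have bounded gradients outside $B(y_j,3)$, uniformly in $j$ and $\nu\in I$. Since $\sigma_{\mu_j}(o,y_j)\to\infty$, it follows that
\[
\frac{t_j+s-\tau_{\mu_j}(x,y_j)}{\sigma_{\mu_j}(x,y_j)}\to0,\qquad
\frac{\sigma_{\mu_j}(x,y_j)}{\sigma_{\mu_j}(o,y_j)}\to1 .
\]
By \eqref{local}, the quotient in the theorem equals
\[
(1+o(1))\,e^{\mu_js}\,\frac{G_{\mu_j}(x,y_j)}{G_{\mu_j}(o,y_j)} .
\]
The $\nu$-derivative of $\log\big(G_\nu(x,y_j)/G_\nu(o,y_j)\big)$ is $\tau_\nu(o,y_j)-\tau_\nu(x,y_j)$, which is bounded. We may therefore replace $\mu_j$ by $\mu$ and apply Theorem~\ref{anc}.
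\end{proof}

We finally check that Theorem~\ref{main} describes almost all of the heat. Recall that $\lambda_0>0$ when $V=0$.

\begin{proposition}\label{mass}
Let $V=0$ and $\delta=\lambda_0/2$. For $x\in M$ and $t\ge1$, the set of $y$ with $d(x,y)<d_0$ or $t>t_*(x,y)$ has measure at most $Ce^{-ct}$ with respect to $p_t(x,y)\,dy$.
\end{proposition}

\begin{proof}
The ball $B(x,d_0)$ has measure $O(e^{-\lambda_0t})$. Suppose that $d\ge d_0$ and $t>t_*$, and put $\nu=-\lambda_0/4$. By \eqref{sizes},
\[
\tau_\nu\le t_*-cd\le(1-c_1)t .
\]
For $\eta>0$, monotonicity of $\tau$ gives
\[
\log G_\nu-\log G_\eta\le(\eta+|\nu|)(1-c_1)t .
\]
By \eqref{local}, $p_t\le Ce^{\nu t}G_\nu$. Fixing $\eta$ sufficiently small, we obtain $p_t\le Ce^{-ct}G_\eta$. Since $\int G_\eta(x,y)\,dy\le1/\eta$, the result follows.
\end{proof}

\section{Open problems}\label{open}

On $\HH^3$ the saddle point formula holds at all times, while in the second model of Section~\ref{models} it does not.

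\begin{question}
For which pairs $(M,V)$ does \eqref{twosided} hold for all $t>0$ and $d\ge1$?
\end{question}

The calculation on $\HH^3$ suggests examining the condition $\tau_\mu(x,y)\asymp d/\sqrt{\mu+\lambda_0}$ as $\mu\downarrow-\lambda_0$. We have not proved that it is sufficient.

\begin{question}
Does Theorem~\ref{main} hold on Cartan--Hadamard manifolds with curvature in $[-b^2,0]$?
\end{question}

Our proof of Proposition~\ref{decay} does not use strict negativity of the curvature, but both parts of the proof of Proposition~\ref{lip} do. The missing estimate is the upper bound $\sigma_\mu^2\le Cd/k^3$, together with its analogues for the higher cumulants.

\end{document}
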